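# Diagonalizing non-Hermitian banded, Toeplitz and hierarchical matrices in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that diagonalizes any $n\times n$ complex matrix with hierarchical off-diagonal rank $k$, to backward error $\delta$, in $nk^{\omega-1}\,\mathrm{polylog}(n/\delta)$ bit operations. Nothing is assumed about symmetry, eigenvalue gaps or diagonalizability. In particular, nonsymmetric tridiagonal matrices and arbitrary Toeplitz and Hankel matrices can be diagonalized in $n\,\mathrm{polylog}(n/\delta)$ bit operations. The previous worst-case bounds were at least quadratic. The proof combines a local form of the Bini–Robol secular linearization with a new pseudospectral shattering theorem whose random perturbation preserves rank structure.

## 1. Introduction

### The problem and previous results

For Hermitian matrices, rank structure makes the eigenproblem nearly linear. Cuppen's divide and conquer [10], accelerated by the fast multipole method [13], handles tridiagonal matrices (Gu and Eisenstat [14]). It extends to hierarchically semiseparable and Toeplitz matrices (Vogel, Xia, Cauley and Balakrishnan [26]; Ou and Xia [19]).

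Whether a fast and provably stable method exists without symmetry is a long-standing problem, already for tridiagonal matrices. QR iteration destroys the structure. Divide and conquer meets subproblems that are defective or exponentially ill-conditioned; see Jessup [15]. To our knowledge, the best previous results are the following.

- **Dense methods.** Banks, Garza-Vargas, Kulkarni and Srivastava [2] diagonalize any matrix to backward error $\delta$ in $n^\omega\,\mathrm{polylog}(n/\delta)$ bit operations. Colbrook recently obtained a deterministic algorithm in exact arithmetic [8] and a Schur decomposition with logarithmic precision [9], both at nearly cubic cost.
- **Structured iterations.** There are methods of quadratic cost in practice for tridiagonal [5], quasiseparable [27] and unitary-plus-low-rank matrices [4]. For $m\times m$ matrix polynomials of degree $d$ there is a backward stable $O(d^2m^3)$ method [1]. These costs rely on observed convergence rates.
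- **Characteristic polynomials.** Pan and Chen [21] treat Toeplitz-like matrices in nearly quadratic arithmetic cost. The characteristic polynomial of a generic Toeplitz matrix costs about $n^{2-1/\omega}$ field operations [16]. With fast root finding [20], this route even gives forward error bounds. But it handles $n$ coefficients of $\Omega(n)$ bits each, so its bit cost is at least quadratic, also for tridiagonal matrices.
- **Scalar polynomials.** Moroz [18] finds the roots of a well-conditioned polynomial in nearly linear bit complexity.

### Results

Fix $\omega>2$ such that $r\times r$ matrices can be multiplied stably in $O(r^\omega)$ operations. One may take $\omega=3$, or any number above the exponent of matrix multiplication [11]. All norms are spectral norms.

For $1\le k\le n$, form a binary tree of intervals with root $\{1,\dots,n\}$ by halving every interval with more than $k$ elements. Its height is $h\le\lceil\log_2(n/k)\rceil$, and every node has at least $k/2$ elements. A matrix is **$k$-hierarchical** if it is given as
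$$A=\sum_I X_IY_I^*,\qquad X_I,Y_I\in\mathbb C^{|I|\times k},$$
where $I$ runs over the nodes and $X_IY_I^*$ is placed in the block $I\times I$.

If the blocks between siblings have rank at most $k/2$ (the HODLR format), then $A$ has this form. This includes matrices of bandwidth $k/2$ and diagonal-plus-rank-$k/2$ matrices.

**Theorem 1.** *Let $A$ be $k$-hierarchical with $\|X_I\|,\|Y_I\|\le1$, and let $0<\delta<1/2$. A randomized algorithm uses*
$$nk^{\omega-1}\,\mathrm{polylog}(n/\delta)$$
*bit operations, on numbers of $\mathrm{polylog}(n/\delta)$ bits. With probability at least $1-\delta$ it returns a diagonal $\Lambda$ and an invertible $V$ in factored form such that*
$$\|A-V\Lambda V^{-1}\|\le\delta,\qquad \|V\|\,\|V^{-1}\|\le (n/\delta)^{O(h+1)}.$$
*Each of $V$ and $V^{-1}$ can be applied to a vector $x$, with error at most $\delta\|x\|$, in $nk\,\mathrm{polylog}(n/\delta)$ bit operations.*

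By scaling, generators of norm $(n/\delta)^{O(1)}$ are also allowed.

**Corollary 2.** *Each of the following can be done with probability at least $1-\delta$.*

1. *Given a Toeplitz matrix and a Hankel matrix with entries of modulus at most $1$, diagonalize their sum to backward error $\delta$ in $n\,\mathrm{polylog}(n/\delta)$ bit operations.*
2. *Given a complex tridiagonal $T$ with entries of modulus at most $1$, compute to within $\delta$ all eigenvalues of $T+\Delta$, for some diagonal $\Delta$ with $\|\Delta\|\le\delta$, in $n\,\mathrm{polylog}(n/\delta)$ bit operations.*
3. *Given an $m\times m$ polynomial $\sum_{i=0}^dA_iz^i$ with $\|A_i\|\le1$, compute the $md$ exact eigenvalues of some $\sum\hat A_iz^i$ with $\|\hat A_i-A_i\|\le\delta$, in $dm^\omega\,\mathrm{polylog}(md/\delta)$ bit operations.*

The bounds in parts 1 and 2 are optimal up to logarithmic factors, since there are $n$ eigenvalues to output.

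Stability is meant as in [2]: polylogarithmic working precision suffices. We do not optimize the logarithms or claim a practical double-precision method. The backward error in Theorem 1 is complex and need not be banded or Toeplitz.

### Method

Bini and Robol [6] showed that a monic matrix polynomial of degree $p$ has a *secular linearization*
$$zI-\mathrm{diag}(\beta_1I,\dots,\beta_pI)+(e\otimes I)[W_1,\dots,W_p],\qquad e=(1,\dots,1)^T.$$
The distinct nodes $\beta_\nu$ can be chosen freely, and the $W_\nu$ come from Lagrange interpolation. They use this freedom to improve conditioning. We use it to reduce dimension.

Near a small square of the complex plane, we replace all distant poles of a secular equation by a few new nodes. The result is a small secular linearization that captures the eigenvalues in the square and their residues. This diagonalizes a well-conditioned diagonal-plus-low-rank matrix in nearly linear time (Section 4).

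Divide and conquer also needs every subproblem to be well conditioned. Dense noise [2] and randomly placed sparse noise [23] destroy rank structure. Diagonal noise fails on a Jordan block [12]. Low-rank noise is known to control the least singular value of a matrix that has few small singular values [22], but the shifts of a banded matrix can have many. We therefore add low-rank noise at every node of the tree (Section 3).

## 2. Conventions and tools

Let $N$ be the least power of two above $C_0n/\delta$, where $C_0$ is a large absolute constant. It suffices to prove failure probability $O(1/N)$. All implied constants depend at most on $\omega$. The algorithm stops if it exceeds its time bound.

"Gaussian" means having independent standard complex Gaussian entries. Input entries and Gaussian variables are read only to working precision; the latter are generated from random bits by the Box–Muller formula. Singular values are written $s_1\ge s_2\ge\cdots$.

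A matrix is **$K$-regular** if its eigenvalues are simple, their pairwise distances are at least $1/K$, and its spectral projectors have norm at most $K$.

**Lemma 3.** *Let $M$ be $K$-regular of order at most $K$, and let $\|M'-M\|\le1/(8K^3)$. Then $M'$ has exactly one eigenvalue within $1/(4K)$ of each eigenvalue of $M$, and its spectral projectors have norm at most $2K^2$.*

*Proof.* On the circle of radius $1/(4K)$ about an eigenvalue of $M$, the spectral expansion gives $\|(z-M)^{-1}\|\le4K^3$. So the resolvent of $M+t(M'-M)$ has norm at most $8K^3$ there for $0\le t\le1$. The number of enclosed eigenvalues is constant in $t$, and Cauchy's formula bounds the projector. ∎

We use the main theorem of [2]. For $C$ of order $m$ with $\|C\|\le1$, it computes with probability at least $1-14/m$ a diagonal $\Lambda$ and a matrix $Z$ with $\|C-Z\Lambda Z^{-1}\|\le\xi$ and $\|Z\|\|Z^{-1}\|\le32m^{2.5}/\xi$. It takes $O(m^\omega\log^2(m/\xi))$ operations on $O(\log^4(m/\xi)\log m)$ bits. We need the following form.

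**Fact 4.** *Let $0<\xi<1/2$, and let $C$ have order $m\ge28$ and norm at most $1/\xi$. In $m^\omega\,\mathrm{polylog}(m/\xi)$ bit operations, with probability at least $1-\xi$, one can compute a diagonal $\Lambda$ and a matrix $Z$ with*
$$\|C-Z\Lambda Z^{-1}\|\le\xi,\qquad\|Z^{\pm1}\|\le(m/\xi)^{O(1)},$$
*together with $Z^{-1}$ to $O(\log(m/\xi))$ bits.*

To obtain this, scale $C$ and run [2] with a polynomially smaller tolerance. Normalize $Z$, invert it numerically [11], and certify the bounds from the Frobenius norms of the computed matrices and residuals. Each trial passes with probability at least $1/2$, so $O(\log(1/\xi))$ trials suffice.

We also need two Gaussian estimates. Let $\Gamma$ be an $a\times b$ Gaussian matrix with $a\ge b$, and let $\eta_i$ be the distance from column $i$ to the span of the others. Then $s_b(\Gamma)^{-2}\le\sum_i\eta_i^{-2}$, and $\eta_i^2$ has the Gamma distribution with shape $a-b+1$. Hence
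$$\mathbb E\,s_b(\Gamma)^{-3}\le2b^{3/2}\ \ (a\ge b+1),\qquad \mathbb E\,s_b(\Gamma)^{-6}\le b^3\ \ (a\ge b+3),\tag{1}$$
$$\mathbb P\{s_b(\Gamma)\le t\}\le b^2t^2\quad(a=b).\tag{2}$$
Estimate (2) uses only the bound on the Gaussian density, so it remains true if a fixed matrix is added to $\Gamma$.

The last tool is the area argument of Banks, Kulkarni, Mukherjee and Srivastava [3].

**Lemma 5.** *Let $R(z)$ be a random rational matrix function whose poles in $|z|<\rho$ are almost surely simple. Suppose $\mathbb P\{\|R(z)\|\ge1/t\}\le at^2$ for all $z$ and all $t>0$. Then*
$$\mathbb E\sum_{|\lambda|<\rho}\|\mathrm{Res}_\lambda R\|^2\le a\rho^2.$$

*Proof.* Near a simple pole $\lambda$, the set $\{\|R\|\ge1/t\}$ has area $(1+o(1))\pi t^2\|\mathrm{Res}_\lambda R\|^2$ as $t\to0$. By Fubini, its expected area in the disc is at most $\pi\rho^2at^2$. Divide by $\pi t^2$ and apply Fatou's lemma. ∎

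## 3. Shattering by hierarchical noise

The next lemma bounds an inverse *linearly* in $1/\tau$. This is essential, because the lemma will be iterated over all levels of the tree. Its proof uses a bordered matrix, as in Grushin problems [24].

**Lemma 6.** *Let $T\in\mathbb C^{m\times m}$ have at most $q$ singular values below $\tau$, where $q\ge1$ and $0<\tau\le1$. Put $w=q+3$. Let $G,H\in\mathbb C^{m\times w}$ and $\Omega\in\mathbb C^{w\times w}$ be independent Gaussian matrices, and let $0<\gamma\le1$. Then $M=T+\gamma G\Omega^{-1}H^*$ is almost surely invertible, and for all $t>0$*
$$\mathbb P\{s_m(M)\le t\}\le(Ct/\tau)^2,\qquad \mathbb E\,s_2(M^{-1})^3\le(C/\tau)^3,$$
*where $C=(m+w)^{O(1)}/\gamma$. For $m=1$ we set $s_2=0$.*

*Proof.* Put $L=\begin{bmatrix}T\\-\gamma H^*\end{bmatrix}$. Let $\mathcal V$ be the span of the right singular vectors of $T$ with singular values below $\tau$. Let $\alpha$ be the least singular value of $H^*|_{\mathcal V}$, with $\alpha=\infty$ if $\mathcal V=0$.

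Write $x=x_1+x_2$ with $x_1\perp\mathcal V$ and $x_2\in\mathcal V$. Then
$$\tau\|x_1\|\le\|Lx\|,\qquad \alpha\|x_2\|\le\gamma^{-1}\|Lx\|+\|H\|\|x_1\|.$$
Thus $s_m(L)\ge\gamma\tau/\Theta$, where $\Theta=1+(1+\|H\|)/\alpha$. By (1) and Cauchy–Schwarz, $\mathbb E\,\Theta^3\le(m+w)^{O(1)}$.

Take a QR factorization $L=U\begin{bmatrix}R\\0\end{bmatrix}$, which depends only on $H$. Then
$$\begin{bmatrix}T&G\\-\gamma H^*&\Omega\end{bmatrix}=U\begin{bmatrix}R&\Gamma_1\\0&\Gamma_2\end{bmatrix}.$$
By unitary invariance, $\Gamma_1$ and $\Gamma_2$ are Gaussian, and $H,\Gamma_1,\Gamma_2$ are independent. In particular the bordered matrix is almost surely invertible. Since $M$ is the Schur complement of $\Omega$, its inverse is the leading block of the inverse of the bordered matrix:
$$M^{-1}=R^{-1}\,[\,I,\ -\Gamma_1\Gamma_2^{-1}\,]\,U^*\begin{bmatrix}I\\0\end{bmatrix}.$$
Consequently, for $j=1,2$,
$$s_j(M^{-1})\le\frac{\Theta(1+\|\Gamma_1\|)}{\gamma\tau}\max\{1,s_j(\Gamma_2^{-1})\}.$$

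For $j=1$, condition on $H$ and $\Gamma_1$. By (2), the maximum is at least $y$ with probability at most $w^2/y^2$, for every $y>0$. Averaging gives the first claim.

For $j=2$, note that $s_{w-1}(\Gamma_2)$ is at least the least singular value of $\Gamma_2$ with one column deleted. Now (1) and independence give the second claim. ∎

Set $\gamma=N^{-8}$. Independently at every node $I$, draw
$$E_I=\gamma G_I\Omega_I^{-1}H_I^*$$
as in Lemma 6, with $m=|I|$ and $q=k+2$. Define recursively
$$M_I=M_I^0+X_IY_I^*+E_I,$$
where $M_I^0=M_{I'}\oplus M_{I''}$ if $I$ has children $I',I''$, and $M_I^0=0$ at a leaf.

**Theorem 7.** *There is $K=N^{O(h+1)}$ such that, with probability $1-O(1/N)$, the following hold at every node $I$.*

1. *The matrices $G_I,H_I,\Omega_I^{\pm1}$ have norm at most $N^2$. Hence $\|M_I\|\le h+2<N$ and $\|M_{\rm root}-A\|\le1/N$.*
2. *$M_I$ is $K$-regular.*
3. *The spectra of $M_I$ and $M_I^0$ are at distance at least $1/K$.*

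*Proof.* There are at most $N$ nodes. The norm bounds in part 1 follow from Markov's inequality and (2). They give $\|E_I\|\le N^{-2}$. The two consequences follow because the terms at each of the $h+1$ depths form a block diagonal matrix.

*Estimates at a fixed shift.* Fix $z\in\mathbb C$ and put
$$\rho_I=\max\{1,s_2((M_I-z)^{-1})\}.$$
Let $\tau_I=1/\max(\rho_{I'},\rho_{I''})$, with $\tau_I=1$ at a leaf. At an internal node, $M_I^0-z$ has at most two singular values below $\tau_I$. So $M_I^0+X_IY_I^*-z$ has at most $k+2$. The latter bound also holds at a leaf, since $|I|\le k$.

Condition on the noise strictly below $I$ and apply Lemma 6, with $1\le C=N^{O(1)}$. This gives $\mathbb E\rho_I^3\le1+C^3$ at a leaf, and otherwise
$$\mathbb E\rho_I^3\le1+C^3(\mathbb E\rho_{I'}^3+\mathbb E\rho_{I''}^3).$$
Thus $\mathbb E\rho_I^3\le(3C^3)^{h+1}$. Put $K_0=(3C^3)^{h+2}$ and $m=|I|$. The first bound of Lemma 6 and Markov's inequality give, respectively,
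$$\mathbb P\{s_m(M_I-z)\le t\}\le K_0t^2,\qquad \mathbb P\{s_{m-1}(M_I-z)\le t\}\le K_0t^3.\tag{3}$$
The second estimate is needed only for $m\ge2$.

*Part 2.* We use a net argument as in [2, 23]. Take a $t$-net of the disc $|z|<N$ with $O(N^2/t^2)$ points, where $t\le1$. Suppose two eigenvalues of $M_I$ in this disc, counted with multiplicity, are within $t$ of each other. Then both are within $2t$ of a net point $z$. Weyl's product inequality gives
$$s_m(M_I-z)\,s_{m-1}(M_I-z)\le4t^2.$$
So $s_m\le2t^{6/5}$ or $s_{m-1}\le2t^{4/5}$. By (3) and a union bound, this has probability $O(N^2K_0t^{2/5})$.

In particular, the eigenvalues in the disc are almost surely simple. By (3) and Lemma 5, the expected sum of the squared norms of their projectors is at most $K_0N^2$. Together with part 1, this shows that every $M_I$ is $K_1$-regular with probability $1-O(1/N)$, where $K_1=(NK_0)^{10}$.

*Part 3.* Condition on the noise strictly below $I$, and suppose that the matrices of the children, if any, are $K_1$-regular. For every $z$, at most one eigenvalue of $M_{I'}$ is at distance less than $1/(2K_1)$ from $z$. On the sum of the other eigenspaces,
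$$x=\sum_\lambda(\lambda-z)^{-1}\Pi_\lambda(M_{I'}-z)x,$$
where the $\Pi_\lambda$ are their projectors. So $M_{I'}-z$ has at most one singular value below $\tau=1/(2NK_1^2)$. The same holds for $I''$.

Lemma 6 therefore applies with this $\tau$ at each eigenvalue $z$ of $M_I^0$; these points are fixed by the conditioning. If $K\ge2CN^3K_1^2$, then $\mathbb P\{s_m(M_I-z)\le1/K\}\le N^{-4}$. Since $s_m(M_I-z)\le\mathrm{dist}(z,\mathrm{spec}\,M_I)$, a union bound over $z$ and $I$ finishes the proof. ∎

## 4. Local secular linearizations

The following identity moves a distant pole to $p$ prescribed nodes.

**Lemma 8.** *For $c\in\mathbb C$, $s>0$ and $1\le\nu\le p$, put*
$$\beta_\nu=c+4s\,e^{2\pi\mathrm i\nu/p},\qquad w_\nu(d)=\frac{\beta_\nu-c}{p\,(d-\beta_\nu)}.$$
*If $|z-c|\le2s$ and $|d-c|\ge8s$, then $|w_\nu(d)|\le1$ and*
$$\Big|\frac1{z-d}-\sum_{\nu=1}^p\frac{w_\nu(d)}{z-\beta_\nu}\Big|\le\frac{2^{-p}}s.$$

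*Proof.* Take $c=0$, $\rho=4s$ and $b(z)=z^p-\rho^p$. Expand $1/((z-d)b(z))$ in partial fractions, using $b'(\beta_\nu)=p\rho^p/\beta_\nu$, and multiply by $-\rho^p$. This gives
$$\sum_\nu\frac{w_\nu(d)}{z-\beta_\nu}=\frac1{z-d}\left(\frac1{1-(z/\rho)^p}+\frac1{(d/\rho)^p-1}\right).$$
The bracket differs from $1$ by at most $2/(2^p-1)$, and $|z-d|\ge6s$. The bound on $w_\nu$ follows from $|d-\beta_\nu|\ge4s$. ∎

In this section $\tilde O$ hides powers of $\log(K/\varepsilon)$.

**Proposition 9.** *Let $B=D+PQ$, where $D=\mathrm{diag}(d_1,\dots,d_m)$, $P\in\mathbb C^{m\times r}$ and $Q\in\mathbb C^{r\times m}$ have dyadic entries of $\tilde O(1)$ bits. Let $K\ge m+r+100$ and $\varepsilon<1$ be given powers of two. Assume that:*

- *$B,D,P,Q$ have norm at most $K$;*
- *$B$ is $K$-regular;*
- *the spectra of $B$ and $D$ are at distance at least $1/K$.*

*With probability at least $1-\varepsilon$, in $\tilde O((m+r)r^{\omega-1})$ bit operations, one can compute a diagonal $\Lambda$ and representations of matrices $W,W'$ with*
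$$\|B-W\Lambda W^{-1}\|\le\varepsilon,\qquad\|W'-W^{-1}\|\le\varepsilon,\qquad\|W^{\pm1}\|\le K^{O(1)}.$$
*The matrices $W,W'$ and their adjoints can be applied to an operand $Y$ with error at most $\varepsilon\|Y\|$. This costs $\tilde O((m+r)r^{\omega-1})$ bit operations if $Y$ has $r$ columns, and $\tilde O((m+r)r)$ if $Y$ is a vector.*

*Proof.* Set $\theta=(\varepsilon/K)^{c_1}$ and $p=c_2\log_2(1/\theta)$, where $c_1$ and then $c_2$ are sufficiently large integer constants. Write $P_i$ for row $i$ of $P$ and $Q_i$ for column $i$ of $Q$.

**Step 1: the secular function.** Define
$$F(z)=I-Q(z-D)^{-1}P=I-\sum_i\frac{Q_iP_i}{z-d_i}.$$
The determinant lemma and the Woodbury formula give
$$\det(z-B)=\det(z-D)\det F(z),\qquad F(z)^{-1}=I+Q(z-B)^{-1}P,\tag{4}$$
$$(z-B)^{-1}=(z-D)^{-1}+(z-D)^{-1}PF(z)^{-1}Q(z-D)^{-1}.\tag{5}$$
Let $\lambda_j$ and $\Pi_j$ be the eigenvalues and projectors of $B$. The residue of $F^{-1}$ at $\lambda_j$ is $R_j=Q\Pi_jP$, and by (5)
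$$\Pi_j=(\lambda_j-D)^{-1}PR_jQ(\lambda_j-D)^{-1}.\tag{6}$$
Since $1\le\|\Pi_j\|\le K$, we have $K^{-4}\le\|R_j\|\le K^3$. We will approximate all pairs $(\lambda_j,R_j)$.

**Step 2: a quadtree.** For a closed square $S$ with center $c_S$ and side $s_S$, put
$$\Delta_S=\{z:|z-c_S|\le2s_S\},\qquad\mathcal N(S)=\{i:|d_i-c_S|<8s_S\}.$$
Start from the square with center $0$ and side $2K$, for which $\mathcal N$ contains every index. Split $S$ into four whenever $|\mathcal N(S)|>r$ and $s_S>1/(16K)$.

Both $\Delta_S$ and $\mathcal N(S)$ shrink from parent to child. Put $\mathcal F(S)=\mathcal N(\text{parent})\setminus\mathcal N(S)$, with $\mathcal F(\text{root})=\emptyset$.

Call a leaf *active* if $|\mathcal N(S)|\le r$. Every point of any other leaf is within $9/(16K)$ of some $d_i$. Hence every eigenvalue of $B$ lies in an active leaf.

The depth is $O(\log K)$. At each depth, an index belongs to $O(1)$ sets $\mathcal N(S)$, so $O(m/r)$ squares are split. Therefore
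$$\#\{\text{squares}\}=\tilde O(1+m/r),\qquad\sum_S|\mathcal F(S)|=\tilde O(m),\tag{7}$$
and the tree is built in $\tilde O(m)$ bit operations.

**Step 3: a small linearization for each active leaf.** Let $\beta_{S,\nu}$ and $w_{S,\nu}$ be the nodes and weights of Lemma 8 for $(c_S,s_S)$. For every square compute the $r\times r$ matrices
$$C_{S,\nu}=\sum_{i\in\mathcal F(S)}w_{S,\nu}(d_i)\,Q_iP_i.$$
Each is one rectangular product, of cost $\tilde O((|\mathcal F(S)|+r)r^{\omega-1})$. By (7), the total is within the claimed bound.

For an active leaf $S$, let $S'$ run over $S$ and all its ancestors, and define
$$F_S(z)=I-\sum_{i\in\mathcal N(S)}\frac{Q_iP_i}{z-d_i}-\sum_{S',\nu}\frac{C_{S',\nu}}{z-\beta_{S',\nu}}.$$
The sets $\mathcal N(S)$ and $\mathcal F(S')$ partition the indices, and $\Delta_S\subseteq\Delta_{S'}$. Lemma 8 gives
$$\|F(z)-F_S(z)\|\le16K^42^{-p}\qquad(z\in\Delta_S\setminus\mathrm{spec}\,D).\tag{8}$$

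Now $F_S$ is the secular function of $B_S=D_S+P_SQ_S$, where
$$D_S=\mathrm{diag}\big((d_i)_{i\in\mathcal N(S)},(\beta_{S',\nu}I_r)_{S',\nu}\big),$$
$$P_S=\begin{bmatrix}(P_i)_{i\in\mathcal N(S)}\\ e\otimes I_r\end{bmatrix},\qquad Q_S=\big[(Q_i)_{i\in\mathcal N(S)},(C_{S',\nu})_{S',\nu}\big].$$
This is the Bini–Robol form on the new nodes, with the nearby poles retained. Its order is at least $p\ge28$ and at most $O(rp\log K)$. The matrices $D_S,P_S,Q_S$ have norm at most $(Kp)^{O(1)}$.

Apply Fact 4 to a rounding of $B_S$. We obtain $\hat B_S=Z_S\Lambda_SZ_S^{-1}$ with
$$\|\hat B_S-B_S\|\le2^{-p},\qquad\|Z_S^{\pm1}\|\le2^{O(p)}.$$
Each call costs $\tilde O(r^\omega)$. By (7), the total cost is $\tilde O((m+r)r^{\omega-1})$, and all calls succeed with probability at least $1-\varepsilon$. No conditioning assumption on $B_S$ is needed.

**Step 4: the local eigenvalues and residues are accurate.** Let $\mathcal U_S$ be the set of points of $\Delta_S$ at distance at least $\theta$ from $\mathrm{spec}\,B\cup\mathrm{spec}\,D$. Fix $z\in\mathcal U_S$.

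By (4), $\|F(z)^{-1}\|\le1+K^4/\theta$. By (8), $F+t(F_S-F)$ is invertible at $z$ for $0\le t\le1$, and $\|F_S(z)^{-1}-F(z)^{-1}\|\le1/2$.

The new nodes are at distance at least $1/(8K)$ from $\Delta_S$, so $\|(z-D_S)^{-1}\|\le1/\theta$. Formula (5) for $B_S$ gives $\|(z-B_S)^{-1}\|\le(p/\theta)^{O(1)}$. For large $c_2$ it follows that $z-B_S-t(\hat B_S-B_S)$ is invertible for $0\le t\le1$. The resolvent identity and (4) also give
$$\|I+Q_S(z-\hat B_S)^{-1}P_S-F(z)^{-1}\|\le1.\tag{9}$$

Suppose the disc $|z-\lambda_j|\le\theta$ lies in $\Delta_S$. It contains no pole of $F$ or $F_S$, and its boundary lies in $\mathcal U_S$. Apply the argument principle along the two homotopies above, using (4). The disc contains exactly one eigenvalue $\mu$ of $\hat B_S$, counted with multiplicity.

Let $u$ be the corresponding column of $Q_SZ_S$ and $v$ the corresponding row of $Z_S^{-1}P_S$. Integrating (9) around the circle gives
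$$|\mu-\lambda_j|<\theta,\qquad\|uv-R_j\|\le\theta.\tag{10}$$

The algorithm keeps those eigenvalues $\mu$ of $\hat B_S$ that satisfy
$$|\mu-c_S|\le s_S,\qquad|\mu-d_i|\ge1/(2K)\quad\text{for all }i\in\mathcal N(S).$$

A kept $\mu$ lies in $\Delta_S\setminus\mathcal U_S$ and is farther than $\theta$ from every $d_i$. It is therefore within $\theta$ of some $\lambda_j$. As $2\theta\le s_S$, (10) applies to it.

Conversely, each $\lambda_j$ lies in an active leaf $S$. The eigenvalue $\mu$ supplied by (10) is kept, because $s_S/\sqrt2+\theta\le s_S$ and $1/K-\theta\ge1/(2K)$.

The vectors $u,v$ have norm at most $2^{O(p)}$, and $\|u\|\|v\|\ge K^{-4}/2$. So, working with $O(p)$ bits, we can rescale them by reciprocal powers of two and round, obtaining dyadic triples with
$$|\mu_j-\lambda_j|\le2\theta,\qquad\|u_jv_j-R_j\|\le2\theta,\qquad\tfrac12\le\|u_j\|\le2.\tag{11}$$
This costs $\tilde O(r^\omega)$ per leaf.

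Two kept values approximate the same eigenvalue exactly when they are within $4\theta$ of each other. Remove duplicates using a search tree indexed by the cells of a grid of mesh $4\theta$. One triple remains for each $j$. Record the leaf $S(j)$ that produced it; then $\mu_j\in\Delta_{S(j)}$.

**Step 5: eigenvectors.** Put $\Lambda=\mathrm{diag}(\mu_j)$ and
$$W_{ij}=\frac{P_iu_j}{\mu_j-d_i},\qquad W'_{ji}=\frac{v_jQ_i}{\mu_j-d_i}.$$
Both matrices have norm at most $K^{O(1)}$, independently of $\varepsilon$. By (6) and (11), column $j$ of $W$ times row $j$ of $W'$ is within $K^{O(1)}\theta$ of $\Pi_j$. Since $\sum\Pi_j=I$ and $\sum\lambda_j\Pi_j=B$,
$$\|WW'-I\|+\|W\Lambda W'-B\|\le K^{O(1)}\theta.$$
For large $c_1$, the identity $W^{-1}=W'(WW')^{-1}$ gives the three asserted bounds.

**Step 6: fast multiplication.** Let $J(S)$ be the set of $j$ for which $S(j)$ is $S$ or a descendant of $S$. Then $\sum_S|J(S)|=\tilde O(m)$. The entries of $W$ are partitioned into the blocks $\mathcal N(S)\times J(S)$ for active leaves and the blocks $\mathcal F(S)\times J(S)$ for all squares.

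A block of the first kind has at most $r$ rows and is formed explicitly, once. On a block of the second kind, Lemma 8 gives
$$\Big|W_{ij}-\sum_{\nu=1}^p\big(w_{S,\nu}(d_i)P_i\big)\frac{u_j}{\mu_j-\beta_{S,\nu}}\Big|\le K^{O(1)}2^{-p}.$$
So the block is approximated by a sum of $p$ explicit products with inner dimension $r$.

A block of either kind, of size $a\times b$, is thus applied to $r$ columns at cost $\tilde O((a+b+r)r^{\omega-1})$, and to a vector at cost $\tilde O((a+b+r)r)$. Summing with (7) gives the stated costs. The same argument applies to $W'$ and to the adjoints.

Finally, consider rounding. Outside Fact 4, each quantity above is obtained in a bounded number of stages of sums, products and scalar divisions. Magnitudes are at most $2^{O(p)}$, and divisors have modulus at least $2^{-O(p)}$. Hence $O(p)$ bits suffice for these steps. ∎

## 5. Proof of Theorem 1

Draw the noise and assume the conclusions of Theorem 7. Enlarge $K$ to a power of two with $K\ge N^5$. Put
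$$r=2k+5,\qquad\varepsilon=K^{-c(h+1)},$$
where $c$ is a large integer constant. Then $\log(K/\varepsilon)=O(\log^3N)$.

We process the tree from the leaves upward. At a node $I$ of height $\ell$ we construct a diagonal $\Lambda_I$ and a matrix $V_I$ with
$$\|M_I-V_I\Lambda_IV_I^{-1}\|\le(\ell+1)K^{-5},\qquad\|V_I^{\pm1}\|\le K^3.\tag{12}$$
Note that $(h+1)K^{-5}\le1/(8K^3)$, so Lemma 3 applies to errors of this size.

Put $V_I^0=V_{I'}\oplus V_{I''}$ and $D=\Lambda_{I'}\oplus\Lambda_{I''}$. At a leaf, let $V_I^0$ be the identity and $D=0$. The matrix $V_I$ will have the form
$$V_I=V_I^0\,W_I\,\Sigma_I,\tag{13}$$
where $W_I$ comes from Proposition 9 and $\Sigma_I$ is diagonal. The factors $W_I$, $\Sigma_I$ and their inverses will have norm at most $K^{O(1)}$, with an exponent independent of $c$ and $\ell$.

**Applying earlier factors.** Unrolling (13) writes $V_I^0$ as a product of $O(h+1)$ block diagonal matrices. Apply them one at a time, using $W'_J$ in place of $W_J^{-1}$ where needed. In this way $V_I^0$, its inverse and its adjoint can be applied to an operand $Y$ with error at most
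$$K^{O(h+1)}\varepsilon\|Y\|\le\sqrt\varepsilon\,\|Y\|.$$
Every node $J$ has $r=O(|J|)$. So the cost is $|I|k^{\omega-1}\,\mathrm{polylog}\,N$ for $r$ columns and $|I|k\,\mathrm{polylog}\,N$ for one vector.

**Merging.** Compute dyadic approximations
$$P\approx(V_I^0)^{-1}[X_I,\ \gamma G_I\Omega_I^{-1}],\qquad Q\approx[Y_I,\ H_I]^*V_I^0,$$
with error at most $K^{O(1)}\sqrt\varepsilon$. The inversion of $\Omega_I$ costs $k^\omega\,\mathrm{polylog}\,N$, by [11] and part 1 of Theorem 7.

Put $B=D+PQ$ and $M'=V_I^0B(V_I^0)^{-1}$. By (12) for the children,
$$\|M'-M_I\|\le\ell K^{-5}+K^{O(1)}\sqrt\varepsilon\le(\ell+\tfrac12)K^{-5}.$$
The children's errors are measured in the original coordinates, so they are not amplified.

Apply Lemma 3 to $M_I$ and to each child, and use parts 2 and 3 of Theorem 7. The eigenvalues of $B$ are at distance at least $1/(2K)$ from each other and from those of $D$. The projectors of $B$ have norm at most $2K^2\cdot K^6$. The matrices $B,D,P,Q$ have norm at most $K^7$.

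Proposition 9 therefore applies with $K^9$ in place of $K$, and returns $\Lambda_I$ and $W_I$. For $\tilde V=V_I^0W_I$ we get
$$\|M'-\tilde V\Lambda_I\tilde V^{-1}\|\le K^6\varepsilon.$$
This proves the first inequality in (12), for any invertible diagonal $\Sigma_I$.

**Rescaling.** The column norms of $\tilde V$ lie between $K^{-O(1)}$ and $K^{O(1)}$. We normalize them so that the exponents do not grow from level to level.

Draw a fresh Gaussian vector $g$ and compute $\tilde V^*g$. With probability $1-O(N^{-3})$, we have $\|g\|\le N^2$ and
$$N^{-2}\|\tilde Ve_j\|\le|(\tilde V^*g)_j|\le N^2\|\tilde Ve_j\|\quad\text{for all }j.$$
For large $c$, the computational error is below a tenth of these lower bounds. Let $(\Sigma_I)_{jj}$ be a power of two within a factor $2$ of the reciprocal of the computed modulus.

The columns of $V_I=\tilde V\Sigma_I$ then have norms in $[N^{-3},N^3]$, so $\|V_I\|\le N^4$. Column $j$ of $V_I$ times row $j$ of $V_I^{-1}$ is a spectral projector of $V_I\Lambda_IV_I^{-1}$. By Lemma 3 its norm is at most $2K^2$. Thus each row of $V_I^{-1}$ has norm at most $2K^2N^3$, and $\|V_I^{-1}\|\le K^3$. This completes the induction.

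**Conclusion.** At the root, (12) and Theorem 7 give
$$\|A-V\Lambda V^{-1}\|\le1/N+(h+1)K^{-5}\le\delta,\qquad\|V\|\|V^{-1}\|\le K^6.$$
Node $I$ costs $|I|k^{\omega-1}\,\mathrm{polylog}\,N$ bit operations, and $\sum_I|I|\le n(h+1)$. The total failure probability is $O(1/N)$. The matrices $V^{\pm1}$ are applied to vectors as described above. ∎

## 6. Proof of Corollary 2

Whenever a rank bound below exceeds $n$, take $k=n$.

### Toeplitz and Hankel matrices

The Fourier transform is known to give Toeplitz matrices low off-diagonal numerical rank [7, 17]. We include an explicit construction.

Index by $\mathbb Z/n$, and put $\zeta=e^{2\pi\mathrm i/n}$ and $\Phi=(\zeta^{ij}/\sqrt n)$. If $T$ is Toeplitz and $Z$ is the cyclic down-shift, then $ZT-TZ$ is supported on the first row and last column. Since $\Phi Z\Phi^*=\mathrm{diag}(\zeta^i)$, the matrix $C=\Phi T\Phi^*$ satisfies
$$C_{ij}=\frac{a_ib_j}{\zeta^j-\zeta^i}\quad(i\ne j),\qquad a_i\in\mathbb C^{1\times2},\ b_j\in\mathbb C^2.$$
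The diagonal of $C$ is a Fourier transform of the cyclic diagonal sums of $T$. All these data have magnitude at most $n^{O(1)}$ and are computed by $O(1)$ FFTs.

Let $I,J$ be disjoint and nonempty, with $J$ a union of at most three arcs. For $t=1,2,4,\dots$, consider the $j\in J$ whose cyclic distance to the complement of $J$ lies in $[t,2t)$. They split into $O(1)$ runs of diameter at most $t/7$.

For a run containing $j_0$, put $c=\zeta^{j_0}$ and $s=t/(2n)$. Then $|\zeta^j-c|\le2s$ on the run, and $|\zeta^i-c|\ge8s$ for $i\in I$. Lemma 8 therefore gives an explicit factorization of the block $C_{I\times J}$, of rank $O(p\log n)$ and error $n^{O(1)}2^{-p}$.

Order the indices as $0,1,-1,2,-2,\dots$. Every tree node is then a union of at most two arcs, so the construction applies to all blocks between siblings.

A Hankel matrix equals $T'R$, with $T'$ Toeplitz and $R$ the reversal matrix. Its transform has entries $\zeta^jC'_{i,-j}$, where $C'=\Phi T'\Phi^*$. For siblings $I,J$, at most one $j\in J$ has $-j\in I$. Store that column separately, and apply the construction to the rest of $-J$.

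Take $p=\Theta(\log N)$ and compute the leaf blocks entry by entry. This gives, in $n\,\mathrm{polylog}\,N$ bit operations, an $O(\log^2N)$-hierarchical matrix within $\delta/2$ of the transformed sum. Apply Theorem 1, and include $\Phi^*$ and the permutation among the factors of $V$. ∎

### Tridiagonal matrices

Replace each pair $T_{i,i+1},T_{i+1,i}$ by a common square root of their product. This gives a complex symmetric matrix $S$. By the three-term recurrence, $S+\Delta$ and $T+\Delta$ have the same characteristic polynomial for every diagonal $\Delta$.

Take $\Delta=N^{-2}\mathrm{diag}(g)$ with $g$ Gaussian, and put $M=S+\Delta$. With probability $1-O(1/N)$ we have $\|\Delta\|\le\delta$ and $\|M\|<4$. The spectrum is almost surely simple, because the discriminant is a nonzero polynomial in $g$.

By the Schur complement formula, $((z-M)^{-1})_{ii}=1/(y-N^{-2}g_i)$ with $y$ independent of $g_i$. This entry has modulus at least $1/t$ with probability at most $N^4t^2$. Lemma 5 gives
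$$\mathbb E\sum_{|\lambda|<4}|(\Pi_\lambda)_{ii}|^2\le16N^4.$$
Since $M$ is symmetric, $\Pi_\lambda=xx^T/(x^Tx)$ for an eigenvector $x$. Hence $\|\Pi_\lambda\|=\sum_i|(\Pi_\lambda)_{ii}|$. So with probability $1-O(1/N)$, all projectors have norm at most $\kappa=N^4$.

Apply Theorem 1 to $M$ with backward error $\eta=\delta/(2n^2\kappa)$. Along the segment from $M$ to $V\Lambda V^{-1}$, all eigenvalues stay in the discs of radius $n\kappa\eta$ about those of $M$. Each connected component of the union of these discs keeps its eigenvalue count and has diameter at most $\delta$. So the computed eigenvalues can be matched to those of $T+\Delta$ within $\delta$. ∎

### Matrix polynomials

Put $n=md$ and $L=A_d+N^{-3}\Gamma$ with $\Gamma$ Gaussian. By Markov's inequality and (2), with probability $1-O(1/N)$ we have $\|L-A_d\|\le\delta$ and $\|L^{-1}\|\le N^{O(1)}$.

Let $S$ be the block up-shift, let $b$ be the last block column of the identity, and put $Y=L^{-1}[A_0,\dots,A_{d-1}]$. The block companion matrix $C=S-bY$ is $O(m)$-hierarchical. Theorem 1 gives, within the stated time, the exact eigenvalues of some $C+E$ with $\|E\|\le\eta=N^{-c}$. Here $c$ is any constant we choose, and $E$ includes the rounding of $Y$.

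It remains to move $E$ onto the coefficients, in the spirit of [25]. The matrix
$$\mathcal K=[(S+E)^{d-1}b,\dots,(S+E)b,\ b]$$
equals the identity when $E=0$. Since $\|S\|\le1$, it is within $N^{O(1)}\eta$ of the identity.

Let $X_1$ be the first block row of $\mathcal K^{-1}$, and let $X$ have block rows $X_j=X_1(S+E)^{j-1}$ for $1\le j\le d$. Then $X$ is also within $N^{O(1)}\eta$ of the identity. For $j<d$ we have $X_jb=0$, and hence $X_j(C+E)=X_{j+1}$. Therefore
$$X(C+E)X^{-1}=S-b\hat Y,\qquad\|\hat Y-Y\|\le N^{O(1)}\eta.$$
This is again a block companion matrix. For large $c$, the polynomial with $\hat A_d=L$ and $[\hat A_0,\dots,\hat A_{d-1}]=L\hat Y$ has the required properties. ∎
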